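\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\spec}{spec}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\D{\Delta}
\newcommand\ol{\overline}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{Profinite rigidity and maps between families of curves}
\author{Claude}
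\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a function field over an arbitrary field of characteristic zero, for example $K=\C(t)$. We prove the Hom-form of Grothendieck's anabelian conjecture, in both its profinite and pro-$\ell$ versions, for maps from smooth varieties to non-isotrivial hyperbolic curves over $K$. Thus, if one family of complex curves fails to dominate a second, non-isotrivial family, then the failure is visible in the action of the monodromy on a finite quotient of the fibre group. We also prove that an open homomorphism between the pro-$\ell$ fundamental groups of closed hyperbolic Riemann surfaces comes from a holomorphic map if and only if it respects the integral Hodge structures of all the associated finite covers.
\end{abstract}

\section{Introduction}

A family of algebraic curves is, among other things, a surface bundle, and one can study its monodromy through the finite quotients of the fundamental group of the fibre. It is natural to ask how much geometry survives this process. One might hope to recover the family itself. More ambitiously, one might hope to recover all of the maps from one family to another.

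Questions of this kind belong to anabelian geometry. Fix a non-empty set of primes $\Sigma$. A smooth, geometrically connected variety $X$ over a field $K$ of characteristic zero gives rise to an extension
\[
1\to\D_X\to\Pi_X\to G_K\to 1,
\]
where $\D_X$ is the maximal pro-$\Sigma$ quotient of the \'etale fundamental group of $X_{\ol K}$ and $G_K=\Gal(\ol K/K)$. If $Y$ is a hyperbolic curve over $K$, then dominant morphisms $X\to Y$ induce open homomorphisms, and we obtain a map
\begin{equation}\label{e:hom}
\Hom^{\rm dom}_K(X,Y)\longrightarrow \Hom^{\rm open}_{G_K}(\Pi_X,\Pi_Y)/\Inn(\D_Y).
\end{equation}
The \emph{Hom-form} of Grothendieck's conjecture over $K$ is the assertion that this map is bijective. Following work of Nakamura and Tamagawa on isomorphisms, Mochizuki \cite{Moc} proved it for subfields of finitely generated extensions of $\Q_\ell$, with $\ell\in\Sigma$. The arithmetic of the base field is central to his proof, and recent extensions such as \cite{Car,Yam} also work over arithmetic fields.

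If $K$ is the function field of a complex variety, then this arithmetic is absent and $G_K$ acts purely by monodromy. Constant curves must now be excluded, because the outer action is trivial for them. For families that vary, Imayoshi and Shiga \cite{IS} proved that the \emph{discrete} monodromy determines the family. Hoshi and Mochizuki \cite{HM} proved a ``geometric version'' of Grothendieck's conjecture for the universal curve over moduli space, by computing the centralizer of its pro-$\Sigma$ monodromy, and Tsujimura \cite{Tsu} did the same over Hurwitz stacks. In topology, Bridson, Reid and Wilton \cite{BRW} showed that punctured-torus bundles over the circle are distinguished from one another by their profinite completions. Building on work of Liu \cite{Liu}, Xu \cite{Xu} has recently proved the same for all lattices $\Gamma<{\rm PSL}(2,\C)$, and has shown that $\Out(\widehat\Gamma)\cong\Out(\Gamma)$. His theorem bears on isomorphisms of full profinite fibre groups whenever the monodromy contains a pseudo-Anosov element.

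All of these geometric results concern isomorphisms. Here we settle the Hom-form, which as far as we know was open even over $\C(t)$. Given a field extension $K/k$, a curve over $K$ is \emph{non-isotrivial} if it does not become isomorphic over $\ol K$ to a curve defined over $\ol k$.

\begin{letterthm}\label{thmA}
Let $k$ be any field of characteristic zero and let $K$ be a finitely generated extension of $k$. Let $X$ be a smooth, geometrically connected variety over $K$ and let $Y$ be a non-isotrivial hyperbolic curve over $K$. Then the map \eqref{e:hom} is bijective for every non-empty set of primes $\Sigma$. It remains bijective if $K$ is replaced by a Galois extension $L/K$ whose group is solvable of finite derived length.
\end{letterthm}

\begin{lettercor}
Let $\mathcal X$ and $\mathcal Y$ be smooth projective families of curves of genus at least $2$ over a smooth connected complex variety $B$, with fibres $X$ and $Y$. Suppose that $\mathcal Y$ is non-isotrivial and that there is no dominant rational map from $\mathcal X$ to $\mathcal Y$ over $B$. Then, for each prime $\ell$, there is a characteristic quotient $Q$ of $\pi_1Y$, of $\ell$-power order, such that no epimorphism $\pi_1X\to Q$ intertwines the outer actions of $\pi_1B$.
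\end{lettercor}

Indeed, as $Q$ varies, the intertwining epimorphisms form an inverse system of finite sets. If none of these sets were empty, then a point of the inverse limit would be an epimorphism of pro-$\ell$ completions intertwining the outer actions of $G_{\C(B)}$. This extends to a map $\Pi_X\to\Pi_Y$ (see Section \ref{s:flat}), and Theorem \ref{thmA} provides a dominant map.

Our second theorem concerns a single pair of Riemann surfaces, and no group action appears in its statement. We write $Y_U$ for the finite cover of $Y$ corresponding to an open subgroup $U\le\D_Y$.

\begin{letterthm}\label{thmC}
Let $X$ and $Y$ be closed Riemann surfaces of genus at least $2$, and let $f:\D_X\to\D_Y$ be an open homomorphism between the pro-$\ell$ completions of their fundamental groups. Then $f$ is induced, up to conjugacy, by a holomorphic map if and only if, for every open subgroup $U\le\D_Y$ with preimage $V$, the map $H^1(Y_U,\Z_\ell)\to H^1(X_V,\Z_\ell)$ restricts to a morphism of Hodge structures $H^1(Y_U,\Z)\to H^1(X_V,\Z)$.
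\end{letterthm}

A different Hodge-theoretic analogue of Mochizuki's theorem, involving the $\C^*$-action on pro-algebraic completions, is due to Wang \cite{Wan}.

Our starting point, the comparison of monodromies on finite quotients, comes from \cite[Theorem 2.4 and Lemma 2.5]{BRW}. There, a profinite isomorphism of bundles forces a numerical invariant of the two monodromies, their order, to agree in every finite characteristic quotient of the fibre group. Omnipotence then supplies a quotient in which independent monodromies have different orders. Our invariant is a finite set of real numbers, which records how parallel transport stretches the Hodge norm of a cyclic cover. We use Kronecker's density theorem, which resembles an abelian form of omnipotence. If $f:\D_X\to\D_Y$ does not preserve integral homology, then there are cyclic quotients whose characters approach the trivial character on $Y$ but not on $X$. Our invariant has a singularity at the trivial character, and this gives a contradiction. (Integrality on homology is also an important intermediate goal in \cite{BF,Liu}, and Hodge norms on finite covers are compared in \cite{McM}.)

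We then use a Sobolev inequality to show that there are only countably many possibilities for $f$. It follows that $f$ is compatible with the Galois group of a finitely generated field, and at that point we can appeal to Mochizuki's theorem.

Homomorphisms of profinite groups are always assumed to be continuous, and $\ell$ denotes a fixed prime in $\Sigma$.

\section{Flat homomorphisms}\label{s:flat}

In this section we isolate the consequence of equivariance that we need. Let $K_0$ be a finitely generated extension of $\Q$, let $k_0$ be a subfield, and let
\[
G=\Gal(\ol K_0/K_0\ol k_0),
\]
a normal subgroup of $G_{K_0}$. Let $X$ be a smooth, geometrically connected variety over $K_0$ and let $Y$ be a hyperbolic curve over $K_0$. Isotriviality refers to the extension $K_0/k_0$. We freely replace $K_0$ by finite extensions. In particular, we choose rational basepoints, so that $G_{K_0}$ acts on $\D_X$ and $\D_Y$, and hence on homomorphisms $f:\D_X\to\D_Y$ by $f^\sigma=\sigma f\sigma^{-1}$.

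If $f$ is open and $U\le\D_Y$ is an open subgroup, then we always write $V=f^{-1}(U)$, and we write
\[
f_U^*:H^1(Y_U,\Z_\ell)\to H^1(X_V,\Z_\ell)
\]
for the induced map, which is injective. The stabilizer of $U$ and $V$ in $G_{K_0}$ is open and acts on both sides. Different choices of basepoints give actions that agree on a smaller open subgroup. We write $G^{(n)}$ for the $n$th term of the closed derived series, with $G^{(0)}=G$.

\begin{definition}
An open homomorphism $f:\D_X\to\D_Y$ is \emph{flat} if, for every open $U\le\D_Y$, there are an open subgroup $G_1\le G$ and an integer $n\geq 0$ such that $f_U^*$ commutes with $G_1^{(n)}$.
\end{definition}

Since $G$ is normal in $G_{K_0}$, the set of flat homomorphisms is preserved by $G_{K_0}$. It is also closed under conjugation. We shall deduce Theorem \ref{thmA} from the following more general statement.

\begin{theorem}\label{t:flat}
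If $Y$ is non-isotrivial, then every flat homomorphism $\D_X\to\D_Y$ is induced, up to conjugacy, by a dominant morphism defined over $\ol K_0$.
\end{theorem}

Open subgroups of $\D_Y$ have trivial centralizer \cite[Proposition 1.4]{MT}. So if a closed subgroup $N\le G_{K_0}$ fixes the conjugacy class of an open homomorphism $f$, then for each $\sigma\in N$ there is a unique $u_\sigma\in\D_Y$ with
\[
f\circ\sigma=\Inn(u_\sigma)\circ\sigma\circ f.
\]
The map $\sigma\mapsto u_\sigma$ is a cocycle by uniqueness, and it is continuous because its graph is closed. Thus $(x,\sigma)\mapsto(f(x)u_\sigma,\sigma)$ extends $f$ to an open homomorphism $\D_X\rtimes N\to\D_Y\rtimes N$. The next observation is our counterpart of \cite[Lemma 2.5]{BRW}.

\begin{lemma}\label{l:flat}
If $f$ is open and its conjugacy class is fixed by $G^{(n)}$ for some $n$, then $f$ is flat.
\end{lemma}

\begin{proof}
Given $U$, choose an open subgroup $G_1\le G$ that preserves $U$ and $V$ and is so small that $u_\sigma\in U$ for all $\sigma\in G_1\cap G^{(n)}$. Inner automorphisms of $U$ act trivially on its cohomology, so $f_U^*$ commutes with $G_1^{(n)}$.
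\end{proof}

\subsection{A counting criterion}

We use Mochizuki's theorem in the following form.

\begin{theorem}[{Mochizuki \cite[Theorem A]{Moc}}]\label{t:moc}
If $\Sigma=\{\ell\}$ and $K$ is finitely generated over $\Q$, then \eqref{e:hom} is bijective for every smooth, geometrically connected variety $X$ and every hyperbolic curve $Y$ over $K$.
\end{theorem}

\begin{proposition}\label{p:criterion}
Let $\Sigma=\{\ell\}$ and let $f:\D_X\to\D_Y$ be open. If the conjugacy class of $f$ has a countable $G_{K_0}$-orbit, then it is induced by a dominant morphism defined over $\ol K_0$.
\end{proposition}

\begin{proof}
The stabilizer of the class is a closed subgroup of countable index, so it is open by Baire's theorem. It is therefore the absolute Galois group of a finite extension of $K_0$. Over this extension, $f$ extends to $\Pi_X\to\Pi_Y$ and Theorem \ref{t:moc} applies.
\end{proof}

\section{Cyclic covers and integrality}\label{s:int}

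Throughout this section, $\Sigma=\{\ell\}$, the curve $Y$ is projective and non-isotrivial of genus $g\ge2$, and $X$ is a curve with smooth compactification $\ol X$. We fix an embedding $\ol K_0\to\C$ and regard $X$ and $Y$ as Riemann surfaces. An open homomorphism between pro-$\ell$ fundamental groups of closed Riemann surfaces will be called \emph{Hodge} if it satisfies the cohomological condition in Theorem \ref{thmC}. Our aim is to prove the following.

\begin{theorem}\label{t:hodge}
Every flat homomorphism $f:\D_X\to\D_Y$ factors through a Hodge homomorphism $\D_{\ol X}\to\D_Y$.
\end{theorem}

Note that every cover $Y_U$ is non-isotrivial. Otherwise its Galois closure over $Y$ would be defined over $\ol k_0$, together with all of its automorphisms, and so would the quotient $Y$.

\subsection{The main argument}

We may assume that $K_0$ is the function field of a smooth, geometrically connected variety $B$ over $k_0$, and that $\ol X$ and $Y$ extend to smooth projective families over $B$, in which the punctures and basepoints extend to disjoint sections. Our embedding determines a point $b_0\in B(\C)$ with fibres $X$ and $Y$. Let $H=\pi_1(B(\C),b_0)$. The group $G$ surjects onto $\widehat H$, and it acts on $\D_X$ and $\D_Y$ through the topological monodromy.

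Choose a path in $B(\C)$ from $b_0$ to a point $b_1$ at which the fibre of the second family is not isomorphic to $Y$. Trivializing the families along this path, we obtain two complex structures $J_0,J_1$ on each of $\ol X$ and $Y$. After an isotopy, they agree near the punctures of $X$. They lift to all finite covers, and we write $*_0,*_1$ for their star operators on $1$-forms.

On the first cohomology of a compactified cover, let $C_i$ be the operator obtained by applying $*_i$ to $J_i$-harmonic representatives. We put $\<\alpha,\beta\>=\int\alpha\wedge\ol\beta$, so that $\<\alpha,C_i\beta\>$ is the Hodge inner product for $J_i$. The operator
\[
R=C_0^{-1}C_1
\]
expresses the second of these inner products in terms of the first, so it is self-adjoint and positive for the first. By Torelli's theorem, $R\neq 1$ on $H^1(Y,\R)$.

Let $T_X=\Hom(\pi_1X,S^1)$ and $T_Y=\Hom(\pi_1Y,S^1)$. A character $\eta\in T_X$ of finite order defines a cyclic cover of $X$. The deck group acts on the first cohomology of the compactified cover, commuting with $R$. We define $\spec(X,\eta)$ to be the set of eigenvalues of $R$ on the $\eta$-eigenspace, and we define $\spec(Y,\chi)$ in the same way. We need three lemmas about these sets.

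\begin{lemma}\label{l:inclusion}
If $f$ is flat and $\chi\in T_Y$ has $\ell$-power order, then
\[
\spec(Y,\chi)\subseteq\spec(X,\chi\circ f)\cup\{1\}.
\]
\end{lemma}

\begin{lemma}\label{l:regular}
For each non-trivial $\eta\in T_X$ there is a finite set $\mathcal S(\eta)\subset\R$ with the following property. If $\eta_n\to\eta$ are characters of finite order and $\lambda_n\in\spec(X,\eta_n)$ converge to $\lambda$, then $\lambda\in\mathcal S(\eta)$.
\end{lemma}

\begin{lemma}\label{l:singular}
For infinitely many $\lambda\in\R$ there is a non-zero class $\xi\in H^1(Y,\R)$ with the following property. If $\xi_n\to\xi$ and the characters $\chi_n=\exp(2\pi i\xi_n/n)$ have finite order, then along a subsequence there are $\lambda_n\in\spec(Y,\chi_n)$ converging to $\lambda$.
\end{lemma}

We first explain how these lemmas imply the theorem.

\begin{proposition}\label{p:integral}
If $f$ is flat, then $f_U^*$ maps $H^1(Y_U,\Z)$ into $H^1(X_V,\Z)$ for every open $U\le\D_Y$.
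\end{proposition}

\begin{proof}
The restriction $V\to U$ is flat, so it is enough to treat $U=\D_Y$. Let $\mathcal G\le T_Y\times T_X$ be the closure of the group of pairs $(\chi,\chi\circ f)$ with $\chi$ of $\ell$-power order. This is a compact Lie group, and it surjects onto $T_Y$.

Suppose that $\mathcal G$ contains an element $(1,\eta)$ with $\eta\ne1$. Choose $\lambda\notin\mathcal S(\eta)\cup\{1\}$ and $\xi$ as in Lemma \ref{l:singular}. The Lie algebra of $\mathcal G$ surjects onto that of $T_Y$, so there is $\xi'\in H^1(X,\R)$ such that
\[
\big(\exp(2\pi i\xi/n),\ \eta\exp(2\pi i\xi'/n)\big)\in\mathcal G
\]
for all $n$. Choose a pair $(\chi_n,\chi_n\circ f)$ within distance $1/n^2$ of this point. Then $\chi_n=\exp(2\pi i\xi_n/n)$ with $\xi_n\to\xi$, while $\chi_n\circ f\to\eta$. Lemma \ref{l:singular} gives $\lambda_n\in\spec(Y,\chi_n)$ converging to $\lambda$ along a subsequence. By Lemma \ref{l:inclusion}, these eventually lie in $\spec(X,\chi_n\circ f)$, which contradicts Lemma \ref{l:regular}.

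Hence $\mathcal G$ is the graph of a continuous homomorphism $T_Y\to T_X$, which is dual to some $A:H_1(X,\Z)\to H_1(Y,\Z)$. Characters of $\ell$-power order separate the points of $H_1(Y,\Z_\ell)$, so $f$ induces $A\otimes\Z_\ell$ on homology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hodge}]
Fix $U$. If $\sigma\in G_{K_0}$ preserves $U$ and $V$, then $(f^\sigma)_U^*=\sigma f_U^*\sigma^{-1}$. This map is integral by Proposition \ref{p:integral}, because $f^\sigma$ is flat. So the orbit of $f_U^*$ is countable, and therefore $f_U^*$ commutes with an open subgroup of the full group $G_{K_0}$.

Let $\gamma\in\pi_1X$ be a loop around a puncture, and suppose that $f(\gamma)\ne1$. Let $U$ be generated by $f(\gamma)$ and an open normal subgroup that does not contain it. Then $\gamma\in V$, and $f(\gamma)$ is non-zero in $H_1(Y_U,\Z_\ell)$. An open subgroup of $G_{K_0}$ acts on the class of $\gamma$, and hence on that of $f(\gamma)$, by the cyclotomic character. But by Weil's theorem, a Frobenius element at a point of good reduction with residue field $\F_q$ acts on $H_1(Y_U,\Z_\ell)$ with eigenvalues of absolute value $q^{1/2}$, so $q$ is not an eigenvalue. This contradiction shows that $f$ factors through $\D_{\ol X}$.

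Finally, Faltings proved that every Galois-equivariant map between Tate modules of abelian varieties over a finitely generated extension of $\Q$ is a $\Z_\ell$-linear combination of homomorphisms \cite[Chapter VI]{FW}. We apply this to the Jacobians of $\ol X_V$ and $Y_U$. Since $f_U^*$ is integral, it is a $\Q$-linear combination of maps induced by homomorphisms, so it is a morphism of Hodge structures.
\end{proof}

\subsection{Proofs of lemmas}

We use two facts about the cohomology of a smooth projective family over a smooth complex variety. The identity component of the Zariski closure of the monodromy group is semisimple \cite[4.2.9]{Del}. The Hodge components of a monodromy-invariant complex class are themselves parallel; this is the theorem of the fixed part \cite[4.1.2]{Del}, which holds for all polarized variations of Hodge structure \cite[Theorem 7.22]{Sch}.

\begin{proof}[Proof of Lemma \ref{l:inclusion}]
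Let $U=\ker\chi$. Extending scalars along a field embedding $\Q_\ell\to\C$ turns $f_U^*$ into an injection $\varphi:H^1(Y_U,\C)\to H^1(X_V,\C)$. It is compatible with deck transformations, so it carries the $\chi$-eigenspace into the $(\chi\circ f)$-eigenspace.

The curves $Y_U$ and $\ol X_V$ extend to smooth projective families over the cover of $B(\C)$ defined by some finite-index subgroup $H_1\le H$. Shrinking $H_1$, we may assume that it fixes each puncture of $X_V$, that $\varphi$ commutes with its $n$th derived subgroup $H_1^{(n)}$ for some $n$, and that its Zariski closure $M$ on $H^1(Y_U)\oplus H^1(\ol X_V)$ is connected. Then $M$ is semisimple, so $H_1^{(n)}$ is Zariski dense in $M$.

The $M$-invariant part of $H^1(Y_U,\C)$ is a constant Hodge substructure, so $R=1$ on it. Its orthogonal complement $W$ is a subvariation, and $W$ contains all eigenvectors of $R$ with eigenvalue other than $1$. There is no non-zero $H_1^{(n)}$-invariant linear functional on $W$. In particular, the classes in $\varphi(W)$ vanish on the loops around the punctures, so $\varphi(W)\subseteq H^1(\ol X_V,\C)$. It follows that $\varphi|_W$ commutes with $M$.

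Thus $\varphi|_W$ is a parallel section of $\Hom(W,H^1(\ol X_V))$, and so are its Hodge components. Conjugation by the star operator multiplies each component by a constant that depends only on its type, so $C_0\varphi C_0^{-1}=C_1\varphi C_1^{-1}$ on $W$. Equivalently, $\varphi R=R\varphi$ on $W$, and the lemma follows.
\end{proof}

For the other two lemmas we work with twisted forms. Given $\eta\in T_X$, an \emph{$\eta$-form} or \emph{$\eta$-function} is a form or function $\alpha$ on the universal cover of $X$ such that $\gamma^*\alpha=\eta(\gamma)\alpha$ for all $\gamma\in\pi_1X$. An $\eta$-form is \emph{exact} if it is the differential of an $\eta$-function, and \emph{harmonic} if it is closed and coclosed. The pairing $\<\alpha,\beta\>$ and the norms $\|\alpha\|_i^2=\<\alpha,*_i\alpha\>$ are defined by integrating over $X$. The two norms are equivalent, uniformly in $\eta$. We use the same terms on $Y$.

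If $\alpha$ and $\beta$ are closed square-integrable $\eta$-forms, then
\begin{equation}\label{e:stokes}
\<\alpha,\beta\>=0\quad\text{whenever $\alpha$ is exact.}
\end{equation}
To see this, write $\alpha=du$. The differentials of the bounded $\eta$-functions $u\min(1,t/|u|)$ converge to $\alpha$ in $L^2$ as $t\to\infty$, so we may assume that $u$ is bounded. Now apply Stokes' theorem, using cut-off functions at the punctures whose Dirichlet energies tend to zero.

\begin{proof}[Proof of Lemma \ref{l:regular}]
For $\lambda\in\R$, say that $(\alpha_0,\alpha_1)$ is a \emph{$\lambda$-pair} for $\eta$ if each $\alpha_i$ is a square-integrable $J_i$-harmonic $\eta$-form, and both $\alpha_1-\alpha_0$ and $*_1\alpha_1-\lambda{*_0}\alpha_0$ are exact. If $\eta$ has finite order, then the two harmonic representatives of a $\lambda$-eigenvector of $R$ in the $\eta$-eigenspace form a $\lambda$-pair. Let $\mathcal S(\eta)$ consist of $1$ and all $\lambda$ for which there is a $\lambda$-pair with $\alpha_0\neq0$.

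If $(\alpha_0,\alpha_1)$ is a $\lambda$-pair and $(\beta_0,\beta_1)$ is a $\lambda'$-pair, then \eqref{e:stokes} and Hermitian symmetry give
\begin{equation}\label{e:pair}
\lambda\<\alpha_0,*_0\beta_0\>=\<\alpha_1,*_1\beta_1\>=\lambda'\<\alpha_0,*_0\beta_0\>.
\end{equation}
So $\alpha_0$ and $\beta_0$ are orthogonal if $\lambda\ne\lambda'$. By \eqref{e:stokes} again, the square-integrable $J_0$-harmonic $\eta$-forms inject into the finite-dimensional twisted cohomology of $X$. Hence $\mathcal S(\eta)$ is finite.

Now let $\eta_n\to\eta$ and $\lambda_n\to\lambda$ be as in the statement, and choose $\lambda_n$-pairs $(\alpha_0^n,\alpha_1^n)$ for $\eta_n$ with $\|\alpha^n_0\|_0=1$. By \eqref{e:pair}, $\|\alpha_1^n\|_1^2=\lambda_n$. After passing to a subsequence, these harmonic forms converge locally uniformly to square-integrable harmonic $\eta$-forms $\alpha_0,\alpha_1$.

Exactness passes to the limit because $\eta\ne1$. Indeed, an $\eta_n$-function $u_n$ satisfies
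\begin{equation}\label{e:period}
(\eta_n(\gamma)-1)\,u_n(x)=\int_x^{\gamma x}du_n,
\end{equation}
and by taking $\gamma$ with $\eta(\gamma)\ne1$ we see that $u_n$ converges if $du_n$ does. Thus $(\alpha_0,\alpha_1)$ is a $\lambda$-pair, and we are done unless $\alpha_0=0$.

In that case $\alpha_1$ is exact, so it is also zero. Both sequences then tend to zero on a compact subset of $X$ outside which $J_0=J_1$. By \eqref{e:stokes}, a harmonic form minimizes the norm in its class, so
\[
\lambda_n\le\|\alpha_0^n\|_1^2=1+o(1)\qquad\text{and}\qquad 1\le\|\alpha_1^n\|_0^2=\lambda_n+o(1).
\]
Hence $\lambda=1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:singular}]
Since $C_0^2=C_1^2=-1$, we have $RC_0=C_0R^{-1}$. As $R\ne1$ and $g\ge2$, there are real classes $e_1,e_2$ and $e_i'=C_0e_i$, all four orthonormal for $J_0$, such that $Re_i=r_ie_i$ and $Re_i'=r_i^{-1}e_i'$ with $r_1>1$ and $r_2\ge1$. For $s\in\R$, put
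\[
\xi=e_1+se_2',\qquad v=se_1'+e_2,\qquad \lambda=\frac{s^2r_1^{-1}+r_2}{s^2+1}.
\]
As $s$ varies, $\lambda$ takes infinitely many values. Let $\xi^\perp=\{a\in H^1(Y,\C):\<a,\xi\>=0\}$. The classes $v$, $C_0v=-se_1+e_2'$ and $C_1v=-sr_1^{-1}e_1+r_2e_2'$ all lie in $\xi^\perp$, and
\begin{equation}\label{e:v}
C_1v\equiv\lambda C_0v\pmod{\C\xi}.
\end{equation}

Let $\chi_n$ be as in the statement. We make two observations about a sequence of closed $\chi_n$-forms $\beta_n$ that converges locally uniformly to a form $\beta$ on $Y$.

First, $[\beta]\in\xi^\perp$. For if $h_n$ is the primitive of the $J_0$-harmonic representative of $\xi_n$ that vanishes at the basepoint, then $n\,d\exp(2\pi ih_n/n)$ is an exact $\chi_n$-form. These forms converge to a representative of $2\pi i\xi$, and \eqref{e:stokes} applies.

Second, if each $\beta_n=du_n$ is exact, then $[\beta]\in\C\xi$. For $n(\chi_n(\gamma)-1)\to2\pi i\xi(\gamma)$, so the identity \eqref{e:period} for $\chi_n$ shows that $u_n(x)/n$ converges, and then that the periods of $\beta$ are proportional to those of $\xi$.

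For large $n$ the character $\chi_n$ is non-trivial, so its eigenspace has dimension $2g-2$. A basis of eigenvectors for $R$ gives $\lambda_{n,j}$-pairs, for $1\le j\le 2g-2$, whose first members are $J_0$-orthonormal. Pass to a subsequence along which $\lambda_{n,j}\to\lambda_j$ and the pairs converge to pairs of harmonic forms on $Y$, with classes $(a_j,a_j')$. By our two observations, $a_j$ and $C_0a_j$ lie in $\xi^\perp$, and
\begin{equation}\label{e:a}
a_j'\equiv a_j,\qquad C_1a_j'\equiv\lambda_jC_0a_j\pmod{\C\xi}.
\end{equation}
Since $Y$ is compact, the $a_j$ are orthonormal. They therefore form a basis of the $(2g-2)$-dimensional space $\xi^\perp\cap C_0\xi^\perp$. This space contains $v$, so $\<v,C_0a_j\>\ne0$ for some $j$. From \eqref{e:v} and \eqref{e:a} we get
\[
\<v,C_1a_j'\>=\lambda_j\<v,C_0a_j\>\qquad\text{and}\qquad\<a_j',C_1v\>=\lambda\<a_j,C_0v\>.
\]
By Hermitian symmetry, $\lambda_j=\lambda$.
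\end{proof}

\section{Counting Hodge homomorphisms}\label{s:count}

We now leave families behind. In this section $X$ and $Y$ are closed Riemann surfaces of genus at least $2$, $\Sigma=\{\ell\}$, and $\D=\D_Y$. A bar over a subgroup denotes its closure.

\begin{theorem}\label{t:count}
There are only countably many conjugacy classes of Hodge homomorphisms $\D_X\to\D$.
\end{theorem}

The complex structures enter only through a bound on Hodge norms that is uniform over all covers.

\begin{lemma}\label{l:norm}
If $f$ is Hodge and surjective, then there is an integer $d$ such that $\|f_U^*\alpha\|^2=d\|\alpha\|^2$ for all open $U\le\D$ and all $\alpha\in H^1(Y_U,\Z)$.
\end{lemma}

\begin{proof}
The $\Z_\ell$-cohomology ring of a closed hyperbolic surface agrees with that of its pro-$\ell$ fundamental group. The map induced by $f$ on $H^2$ is multiplication by some $d\in\Z_\ell$. Since $U$ and $V$ have the same index, the restriction $V\to U$ has the same degree $d$. So $f_U^*$ multiplies cup products by $d$, and integrality shows that $d\in\Z$. The lemma follows because $f_U^*$ commutes with the star operators.
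\end{proof}

\subsection{Cut systems}

A \emph{cut system} on $Y$ is a collection of disjoint oriented simple closed curves $a_1,\dots,a_m$ whose complement is connected and contains the basepoint. It expresses $\pi_1Y$ as a multiple HNN extension of the fundamental group $A$ of the complement, with stable letters $t_j$ and cyclic edge groups $Z_j\le A\cap t_jAt_j^{-1}$. Let $\Theta\le\D$ be the subgroup generated \emph{abstractly} by $\ol A$ and $t_1,\dots,t_m$. Killing $A$ defines an epimorphism $p$ from $\D$ to the pro-$\ell$ completion of the free group $F_m$ on the $t_j$, and $p(\Theta)=F_m$.

\begin{proposition}\label{p:cut}
If $f$ is Hodge and surjective and $m\ge3$, then $f$ maps a finite-index subgroup of $\pi_1X$ into a conjugate of $\Theta$.
\end{proposition}

The proof uses an elementary Sobolev inequality, Lemma \ref{l:sobolev}, which is proved in the appendix.

\begin{proof}
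Let $\mathcal T$ be the graph with vertex set $\D/\ol A$ and edge set $\bigsqcup_j\D/\ol Z_j$, in which $x\ol Z_j$ joins $x\ol A$ to $xt_j\ol A$. The connected components of $\mathcal T$, as an abstract graph, are indexed by $\D/\Theta$. The group $\pi_1X$ acts through $f$, and we must find a component with a finite orbit.

Fix a finite generating set $S$ of $\pi_1X$. Let $\theta:\D\to\Z_\ell^3$ record intersection numbers with $a_1,a_2,a_3$, so that $\theta(\ol A)=0$. As $f$ is Hodge and surjective, $\theta f(\pi_1X)$ is a subgroup of $\Z^3$ of finite index prime to $\ell$. Given an open normal subgroup $U_0\le\D$, put $U=U_0\cap\theta^{-1}(\ell^n\Z_\ell^3)$, and let $\mathcal V$ and $\mathcal E$ be the vertex and edge sets of $U\backslash\mathcal T$. When $n$ is large in terms of $U_0$, Lemma \ref{l:sobolev} applies to $\mathcal V$ and to each orbit in $\mathcal E$, with $q=\ell^n$ and $Q=\D/U$. In what follows, \emph{bounded} means bounded independently of $U_0$ and $n$. We shall construct chains $\nu\in\Z[\mathcal V]$ and $\zeta(s)\in\Z[\mathcal E]$, for $s\in S$, such that
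\begin{equation}\label{e:chains}
\partial\zeta(s)=s\nu-\nu,\qquad\sum_{x\in\mathcal V}\nu(x)\ne0,\qquad\text{$\|\nu\|_1$ and $\|\zeta(s)\|_1$ are bounded.}
\end{equation}

\smallskip\noindent\emph{Step 1: three cohomologous cocycles.}
Let $v$ be the base vertex. For $y\in\pi_1Y$, project the path from $v$ to $yv$ in the Bass--Serre tree to a chain in $\Z[\mathcal E]$. This defines a cocycle on $\pi_1Y$. It extends continuously to $\D\to\Z_\ell[\mathcal E]$, because $\Z_\ell[\mathcal E]\rtimes\D/U$ is a pro-$\ell$ group. Pulling back by $f$, we obtain a cocycle $z:\pi_1X\to\Z_\ell[\mathcal E]$ with $\partial z(\gamma)=\gamma v-v$.

The $j$th orbit in $\mathcal E$ is $\D/U_j$, where $U_j=U\ol Z_j$. Under Shapiro's isomorphism, the corresponding component of $[z]$ is $f_{U_j}^*\omega_j$, where $\omega_j\in H^1(Y_{U_j},\Z)$ is dual to a degree-one lift of $a_j$. The class $\omega_j$ is represented by the lift of a fixed form supported in a collar of $a_j$, so its Hodge norm is bounded. By Lemma \ref{l:norm}, $f_{U_j}^*\omega_j$ is an integral class of bounded norm.

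Write $\delta w(\gamma)=\gamma w-w$. By integrality, there is $w\in\Z_\ell[\mathcal E]$ such that $z'=z+\delta w$ takes values in $\Z[\mathcal E]$. Integrating the harmonic representatives of the classes $f_{U_j}^*\omega_j$ along the lifts of loops in $X$ gives a cocycle $b:\pi_1X\to\R[\mathcal E]$, and
\[
z'=b+\delta u\quad\text{for some }u\in\R[\mathcal E].
\]
The norms $\|b(s)\|_2$ are bounded for $s\in S$. This follows from the mean value inequality for harmonic forms, applied in the lifts of a fixed finite set of discs that cover $X$.

\smallskip\noindent\emph{Step 2: rounding.}
The function $\psi=\exp(2\pi iu)$ on $\mathcal E$ satisfies $\|s\psi-\psi\|_2\le2\pi\|b(s)\|_2$. By Lemma \ref{l:sobolev}, on each orbit it lies within $1/5$ of a constant, except at a bounded number of points. We can therefore write $u=u_0+u_1+r$, where $u_0$ is constant on orbits, $u_1$ is integer-valued, $|r|\le1/2$ everywhere, and $|r|\le1/8$ away from the exceptional points. Put
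\[
\zeta=z'-\delta u_1=b+\delta r.
\]
Then $\zeta(s)$ is integer-valued and $|\zeta(s)|\le|b(s)|+1$. It vanishes at an edge $e$ unless $|b(s)(e)|\ge3/4$ or one of $e$ and $s^{-1}e$ is exceptional. So $\|\zeta(s)\|_1$ is bounded for $s\in S$.

Now $\partial\zeta=\delta\nu'$, where $\nu'=v+\partial(w-u_1)\in\Z_\ell[\mathcal V]$ has coefficients that sum to $1$. As $\pi_1X$ is transitive on $\mathcal V$, the function $\nu'-\nu'(v)$ is integer-valued, and $\|s\nu'-\nu'\|_2$ is bounded. A second application of Lemma \ref{l:sobolev} shows that, for large $n$, we can subtract a constant from $\nu'$ to obtain an integer-valued function $\nu$ with $\|\nu\|_1$ bounded. Since $\ell$ divides $|\mathcal V|$, the coefficients of $\nu$ sum to $1$ modulo $\ell$. This proves \eqref{e:chains}.

\smallskip\noindent\emph{Step 3: passing to the limit.}
Choose a nested sequence of such subgroups $U$ with trivial intersection. For each, lift $\nu$ and the $\zeta(s)$ to signed sums of boundedly many vertices and edges of $\mathcal T$. Along a subsequence, the numbers of terms and their signs are constant, and the terms converge. The limits are finite integral chains in $\mathcal T$. They satisfy $\partial\zeta(s)=s\nu-\nu$ in every finite quotient, and hence in $\mathcal T$. The image of $\nu$ in $\Z[\D/\Theta]$ is therefore invariant under $\pi_1X$. It is non-zero because its coefficients have non-zero sum, so its support contains the required finite orbit.
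\end{proof}

\subsection{Subgroups with three generators}

Open subgroups of $\D$ need at least four generators, and closed subgroups of infinite index have cohomological dimension at most $1$ \cite[p.~44, Exercise 5(b)]{Ser}. So every closed subgroup generated by three elements is a free pro-$\ell$ group. Non-abelian free pro-$\ell$ groups have trivial centre, and two facts follow:
\begin{enumerate}
\item[(a)] if $x^n=y^n$ in $\D$ and $n\ne0$, then $x=y$;
\item[(b)] only the identity centralizes a pair of non-commuting elements of $\D$.
\end{enumerate}

\begin{lemma}\label{l:three}
Fix a cut system on $Y$ with $m=4$. There is a countable subset $\mathcal D\subset\D$ with the following property. If $f$ is Hodge and surjective, and $\Lambda\le\pi_1X$ is generated by three elements and satisfies $f(\Lambda)\le\Theta$, then $f$ maps a finite-index subgroup of $\Lambda$ into a conjugate of $\mathcal D$.
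\end{lemma}

\begin{proof}
Let $\theta:\D\to\Z_\ell^4$ record intersection numbers with the four curves, and let $U$ be the preimage of $\theta f(\Lambda)+\ell^n\Z_\ell^4$. This is a normal subgroup of index at least $\ell^n$ that contains $\ol A$ and $f(\Lambda)$. The graph dual to the lifted cut system in $Y_U$ is the Cayley graph of $\D/U$ with respect to the $t_j$.

Write the image of each generator of $\Lambda$ as a word in the $t_j^{\pm1}$ and elements of $\ol A$. These words trace loops in the Cayley graph whose lengths do not depend on $n$, so for large $n$ they all miss some edge. Every edge of a finite Cayley graph lies on a cycle, so the corresponding curve $c\subset Y_U$ is non-separating. Let $D=\pi_1(Y_U\smallsetminus c)$, a free group of rank $r\ge3$. Approximating the letters from $\ol A$ by elements of $A$, we see that $f(\Lambda)\le\ol D$.

Let $Y_W\to Y_U$ be the cyclic cover of degree $\ell$ dual to $c$, so that $\ol D\le W$. Restriction $H^1(Y_U,\F_\ell)\to H^1(D,\F_\ell)$ is onto. Choose $r$ classes that restrict to a basis, and pull them back to $Y_W$. They remain linearly independent, and their cup products vanish because the cover has degree $\ell$. The mapping class group surjects onto the symplectic group over $\F_\ell$, so these classes are dual to the curves of a cut system on $Y_W$.

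Let $p$ be the associated map from $W$ to the pro-$\ell$ completion of $F_r$. Its restriction to $\ol D$ is onto, because it is onto modulo the Frattini subgroup. Since $\ol D$ is generated by $r$ elements and free pro-$\ell$ groups of finite rank are Hopfian, $p|_{\ol D}$ is an isomorphism. We fix one such $p$ for each of the countably many pairs $(U,c)$, and we let $\mathcal D$ be the union of the countable groups $(p|_{\ol D})^{-1}(F_r)$.

By Proposition \ref{p:cut}, applied to $f^{-1}(W)\to W$, the map $pf$ sends a finite-index subgroup $\Lambda'\le\Lambda$ into a conjugate of $F_r$. As $f(\Lambda')\le\ol D$, it follows that $f(\Lambda')$ lies in a conjugate of $(p|_{\ol D})^{-1}(F_r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:count}]
By (a), a homomorphism $f$ is determined by its restriction to any open subgroup. Both groups have only countably many open subgroups, so we may pass to covers and assume that $f$ is surjective and that $Y$ has genus at least $4$.

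Fix a cut system with $m=4$. By Proposition \ref{p:cut}, after conjugating $f$ we have $f(\Gamma)\le\Theta$ for some finite-index subgroup $\Gamma\le\pi_1X$. Choose generators $\gamma_1,\dots,\gamma_N$ of $\Gamma$ such that $f(\gamma_1)$ and $f(\gamma_2)$ do not commute, and let $\Lambda_i=\<\gamma_1,\gamma_2,\gamma_i\>$. By Lemma \ref{l:three}, there are finite-index subgroups $\Lambda_i'\le\Lambda_i$ such that $f|_{\Lambda_i'}$ is conjugate to a homomorphism $\rho_i$ with values in $\mathcal D$. There are only countably many possibilities for the list $(\gamma_i,\Lambda_i',\rho_i)_{i\le N}$.

Suppose that $f$ and $f'$ give the same list. Then there are $x_i\in\D$ such that $f'=\Inn(x_i)\circ f$ on $\Lambda_i'$, and hence on $\Lambda_i$ by (a). Every $\Lambda_i$ contains $\gamma_1$ and $\gamma_2$, so the $x_i$ are all equal, by (b). Thus $f'=\Inn(x_1)\circ f$ on $\Gamma$. By (a) this equality holds on $\pi_1X$, and by continuity it holds on $\D_X$.
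\end{proof}

\section{End of the proofs}

\begin{proof}[Proof of Theorem \ref{thmC}]
A homomorphism induced by a non-constant holomorphic map is clearly Hodge. For the converse, choose a finitely generated field $K_0\subset\C$ over which $X$, $Y$ and their basepoints are defined. An open homomorphism $f$ is Hodge exactly when each $f_U^*$ is induced by a homomorphism between the Jacobians of $X_V$ and $Y_U$. Such homomorphisms are defined over $\ol K_0$ and can be conjugated by $G_{K_0}$, so $G_{K_0}$ preserves the set of Hodge homomorphisms. Theorem \ref{t:count} and Proposition \ref{p:criterion} complete the proof.
\end{proof}

To pass to affine targets and to other sets of primes, we use the standard device of working with all ramified covers (cf.\ \cite{Moc}). It relies on a classical uniqueness statement.

\begin{lemma}\label{l:unique}
In characteristic zero, a dominant morphism from a smooth variety to a smooth projective curve of genus at least $2$ is determined by its action on $H_1(-,\Z_\ell)$.
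\end{lemma}

\begin{proof}
We may work over $\C$. Embed the curve in its Jacobian. The difference of two morphisms with the same action is trivial on homology, so it is constant. Translation by this constant restricts to an automorphism of the curve that acts trivially on homology, and such an automorphism is the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:flat}]
Suppose first that $\Sigma=\{\ell\}$ and that $Y$ is projective. If $X$ is a curve, then Theorems \ref{t:hodge} and \ref{t:count} show that there are only countably many conjugacy classes of flat homomorphisms. In general, the Lefschetz theorem \cite[Part II, \S5.1]{GM}, applied to an affine open subset of $X$, provides a smooth curve $X'\to X$ over $\ol K_0$ such that $\D_{X'}\to\D_X$ is onto. Flat homomorphisms restrict to flat homomorphisms on $\D_{X'}$, so countability holds for $X$ too. Since $G_{K_0}$ preserves flatness, Proposition \ref{p:criterion} applies.

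Now let $\Sigma$ and $Y$ be arbitrary. Consider the cofinal family of open normal subgroups $U\le\D_Y$ such that the compactification $\ol Y_U$ has genus at least $2$ and is ramified over every puncture of $Y$. Each $\ol Y_U$ is non-isotrivial, for otherwise the deck group, the quotient $\ol Y$ and the branch locus would all be defined over $\ol k_0$. The map $f$ induces a flat homomorphism between the pro-$\ell$ fundamental groups of $X_V$ and $\ol Y_U$. By the first case, this comes from a dominant morphism $\mu_U:X_V\to\ol Y_U$.

By Lemma \ref{l:unique}, the $\mu_U$ are compatible as $U$ varies, and $\mu_U\circ\gamma=f(\gamma)\circ\mu_U$ for all $\gamma\in\D_X$. They therefore descend to a single morphism $\mu:X\to\ol Y$. Suppose that $\mu(x)$ were a puncture of $Y$, and choose a holomorphic disc through $x$ on which $\mu$ has finite local degree $e$. The disc lifts to every $X_V$, so the ramification index of every $\ol Y_U$ over $\mu(x)$ divides $e$. But these indices are unbounded. Hence $\mu(X)\subseteq Y$. Finally, the $\mu_U$ form a compatible system of $f$-equivariant lifts of $\mu$, which means that $\mu$ induces $f$ up to conjugacy.
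\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
It is enough to work over $L$, since we may take $L=K$. If two dominant morphisms over $\ol K$ induce the same conjugacy class of maps $f:\D_X\to\D_Y$, then for small $U$ they have lifts $X_V\to\ol Y_U$ that agree on homology. They are therefore equal, by Lemma \ref{l:unique}. In particular, \eqref{e:hom} is injective.

Choose finitely generated fields $k_0\subseteq k$ and $K_0\subseteq K$, with $k_0\subseteq K_0$, such that $X$ and $Y$ are defined over $K_0$, $K=kK_0$, and $k$ and $K_0$ are algebraically independent over $k_0$. The groups $\D_X$ and $\D_Y$ are the same over $\ol K_0$ as over $\ol K$, and $G_{K\ol k}$ surjects onto $G=\Gal(\ol K_0/K_0\ol k_0)$. Since $\Gal(L/K)$ is solvable, the image of $G_{L\ol k}$ contains $G^{(n)}$ for some $n$.

An open homomorphism $\Pi_X\to\Pi_Y$ over $G_L$ restricts to an open homomorphism $f:\D_X\to\D_Y$ whose conjugacy class is fixed by $G_L$. By Lemma \ref{l:flat}, $f$ is flat, so by Theorem \ref{t:flat} it is induced by a dominant morphism $\mu$ over $\ol K$. Every $G_L$-conjugate of $\mu$ induces the same class, so by uniqueness $\mu$ is defined over $L$. Finally, two homomorphisms $\Pi_X\to\Pi_Y$ over $G_L$ that restrict to $f$ are equal, because $f(\D_X)$ has trivial centralizer in $\D_Y$. So $\mu$ induces the given homomorphism, up to conjugation by $\D_Y$.
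\end{proof}

\section{Other bases and other characteristics}

Our argument uses archimedean analysis twice, first to prove integrality and then to count. It therefore says nothing about positive characteristic, where one must also allow for Frobenius twists.

\begin{question}
Let $K$ be a function field over an algebraically closed field of characteristic $p\ne\ell$, and let $Y$ be a non-isotrivial hyperbolic curve over $K$. Is every open homomorphism $\Pi_X\to\Pi_Y$ over $G_K$, with $\Sigma=\{\ell\}$, induced by a dominant morphism between the perfections of $X$ and $Y$?
\end{question}

In the proof of Proposition \ref{p:integral}, the algebraic nature of the families was needed only for Lemma \ref{l:inclusion}. It is natural to look for a group-theoretic substitute.

\begin{question}
For which pairs of topological surface bundles over a common base is it true that every open homomorphism of pro-$\ell$ fibre groups that intertwines the monodromies is conjugate to the completion of a homomorphism of discrete groups?
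\end{question}

\appendix
\section{Appendix: A Sobolev inequality}

Here we prove the estimate used in Section \ref{s:count}. Norms are taken with respect to counting measure. The important point is that the constant $M$ does not depend on $N$.

\begin{lemma}\label{l:sobolev}
Let $\Gamma$ be a group with a finite generating set $S$ and an epimorphism to $\Z^3$. For every $E>0$ there is a constant $M$ such that the following holds for every $N$ and all $q\ge q_0(N,E)$. Suppose that $\Gamma\to(\Z/q)^3$ factors through a quotient $Q$ of order at most $Nq^3$, and that $\Omega$ is a transitive $Q$-set with an equivariant map to $(\Z/q)^3$. If $\psi:\Omega\to\C$ has mean $\kappa$ and $\|s\psi-\psi\|_2\le E$ for all $s\in S$, then
\[
\sum_{|\psi(x)-\kappa|>1/5}|\psi(x)-\kappa|^2\le M.
\]
\end{lemma}

\begin{proof}
The constants $c_i$ depend only on $S$ and the map to $\Z^3$. The Cayley graph of $(\Z/q)^3$ with respect to $S$ has diameter at most $c_1q$, so that of $Q$ has diameter at most $c_2Nq$. Thus $\|y\psi-\psi\|_2\le c_2NqE$ for all $y\in Q$, and averaging over $y$ gives $\|\psi-\kappa\|_2\le c_2NqE$. The support of the function
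\[
\rho=\max(|\psi-\kappa|-1/10,\,0)
\]
therefore has at most $(10c_2NqE)^2$ points. For large $q$ this is less than $q^3/2$.

For $t\in(\Z/q)^3$, let $h(t)$ be the $2$-norm of the restriction of $\rho$ to the fibre over $t$. Then $h$ vanishes on at least half of $(\Z/q)^3$, and the triangle inequality gives $\|sh-h\|_2\le\|s\rho-\rho\|_2\le E$. The Sobolev inequality $\|h-\operatorname{mean}(h)\|_6\le c\|\nabla h\|_2$ on the $3$-torus is invariant under scaling, so by piecewise linear interpolation it holds on $(\Z/q)^3$ with a constant independent of $q$. Since $h$ vanishes on half of the points, we deduce that $\|h\|_6\le c_3E$.

If $|\psi(x)-\kappa|>1/5$, then $|\psi(x)-\kappa|\le2\rho(x)$, and $h>1/10$ at the image of $x$. So the sum in the statement is at most
\[
4\sum_{h(t)>1/10}h(t)^2\le4\cdot10^4\,\|h\|_6^6\le4\cdot10^4(c_3E)^6.\qedhere
\]
\end{proof}

\end{document}
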